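\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{problem}[subsection]{Problem}

\title{On $K$-contact non Sasakian rational homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We give explicit simply connected rational homology $5$-spheres which are $K$-contact and have no Sasakian structure. They are Seifert bundles over a symplectic orbifold with the Betti numbers of $\C P^2$, whose singularities occur on no algebraic surface with these Betti numbers. The orbifold comes from a factorization of a braid on four strands.
\end{abstract}
\maketitle

\section{Introduction}

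Boyer and Galicki asked whether a closed simply connected $K$-contact manifold can fail to be Sasakian (\cite{BG}, Open Problems 7.4.1 and 10.2.1). Such manifolds were found by Hajduk and Tralle \cite{HT} in dimensions at least $9$, by Mu\~noz and Tralle \cite{MT1} in dimension $7$, and by Mu\~noz \cite{M2} in dimension $5$. All these examples need nontrivial rational cohomology. This leaves the following stronger form of the question.

\begin{problem}\label{probl}
Can a simply connected rational homology sphere be $K$-contact without admitting a Sasakian structure?
\end{problem}

\noindent We show that it can, already in dimension five.

\begin{thm}\label{thm:main}
Let $I$ be a finite set of positive integers containing $9,10,\dots,35$. Let $m_j>1$, $j\in I$, be pairwise coprime integers with $\gcd(m_j,535j)=1$. Let $M$ be the closed simply connected spin $5$-manifold with
\begin{equation}\label{eq:H2}
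H_2(M;\Z)=\bigoplus_{j\in I}(\Z/m_j)^{2g_j},\qquad 2g_j=535j^2+13j+2.
\end{equation}
Then $M$ admits a $K$-contact structure, and no closed Sasakian manifold has the integral homology of $M$.
\end{thm}

\noindent The manifold $M$ exists and is unique by \cite{Sm}. One may take, for instance, $I=\{9,\dots,35\}$ and any $27$ distinct primes $m_j>107$.

A contact form $\eta$ is called {\bf{\em $K$-contact}} if $\operatorname{Ker}\eta$ has a complex structure which is compatible with $d\eta$ and invariant under the Reeb flow. Such a complex structure induces an almost complex structure on the cone $M\times\mathbb{R}^{>0}$. When the latter is integrable, the structure is called {\bf{\em Sasakian}}.

Let us recall what is known in dimension five. Koll\'ar \cite{K1}, \cite{K2} observed that the torsion of $H_2(M)$ records the genera of the isotropy surfaces of a circle action. He used this to find rational homology spheres with fixed point free circle actions and no Sasakian structure. The papers \cite{MRT} and \cite{CMRV} produced $K$-contact manifolds with no {\it semi-regular} Sasakian structure, that is, none whose orbit space is a manifold. Mu\~noz \cite{M2} removed this restriction, and Mu\~noz and Rojo \cite{MR} made his examples effective and enlarged the family. These examples have $b_2=2$. Their orbit space contains three disjoint surfaces of positive square, which the Hodge index theorem forbids on an algebraic surface.

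The orbit space of a rational homology sphere has $b_2=1$, so it contains no disjoint symplectic surfaces at all. In the semi-regular case, studied in \cite{MT2}, it is a symplectic homotopy $\C P^2$, and no exotic one is known. Our orbit space is singular, and it is the singularities which distinguish it from every algebraic surface.

\begin{thm}\label{thm:plane}
There is a closed symplectic $4$-orbifold $X$ with the Betti numbers of $\C P^2$, with simply connected smooth locus, and with exactly two singular points, of types $\frac15(1,2)$ and $\frac1{107}(1,70)$. No normal complex projective surface with the Betti numbers of $\C P^2$ has exactly these singularities.
\end{thm}

\noindent For rational double points the situation is different. Jo and Park \cite{JP} proved that the symplectic and the algebraic lists of singularities then coincide, with one possible exception.

Our construction starts with a symplectic sphere with one node in a rational elliptic surface. The sphere represents twice the fibre class and misses a fibre of type $II^*$. We obtain it from a braid factorization, a method due to Rudolph \cite{Ru}; see also \cite{KK}, \cite{O}, and \cite{GS} for other symplectic curves which are not algebraic. We then blow up three points and contract two chains of spheres, as in the algebraic constructions of \cite{KM}, \cite{K3}, \cite{HK}.

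For the obstruction we follow Koll\'ar in using many isotropy curves of different genera. We show that their genera determine the singularities of the orbit space. A surface with these singularities would have a double cover containing two disjoint divisors of positive square. Thus the Hodge index theorem is again the reason, but it is violated only on a cover.

As a byproduct we get a periodic $K$-contact flow on $S^5$ which is not conjugate to any Sasakian Reeb flow (Section \ref{sec:by}). We do not settle the case $b_2=1$, nor Problem \ref{probl} in dimensions above five.

\section{Seifert bundles}\label{sec:seifert}

Below $X$ is a closed $4$-orbifold with isolated cyclic singularities, and $X^\circ$ is its smooth locus. Homology has integer coefficients. We use the correspondence between $K$-contact manifolds and symplectic orbifolds (\cite{BG}, Chapter 7) in both directions.

A closed Sasakian $5$-manifold $M$ has a quasi-regular Sasakian structure \cite{R}. It is then a Seifert bundle over a normal projective surface $X$ with cyclic quotient singularities. Over the smooth locus, the multiple fibres lie over curves $D_i$, of multiplicities $m_i>1$. These curves are smooth in $X^\circ$, at most two of them pass through any point of $X$, and curves which meet have coprime multiplicities \cite{K1}, \cite{K2}.

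Conversely, let $X$ be symplectic. Let $D_i\subset X^\circ$ be symplectic surfaces which meet orthogonally and positively, with no triple points, and let $m_i$ be pairwise coprime. Then $X$ has a symplectic orbifold structure with isotropy $\Z/m_i$ along $D_i$ (\cite{M1}, Propositions 22 and 23). A class $B\in H^2(X^\circ)$ and integers $b_i$ define an orbifold line bundle with Chern class
\begin{equation}\label{eq:c1}
c=B+\sum_i\frac{b_i}{m_i}[D_i].
\end{equation}
Suppose that $\gcd(b_i,m_i)=1$ and that $B$ restricts to a generator of $H^2$ of the link of each singular point. Then all local groups act faithfully on the fibres, so the unit circle bundle $M$ is a manifold. If $c$ is the class of an orbifold symplectic form, a suitable connection form is a $K$-contact form on $M$.

The homology of such bundles was computed by Koll\'ar and Mu\~noz (\cite{K2}; \cite{M1}, Theorem 36).

\begin{thm}\label{thm:homology}
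Let $M\to X$ be a Seifert bundle with Chern class $c$ and isotropy surfaces $D_i$ of genera $g(D_i)$ and multiplicities $m_i$. Put $m=\operatorname{lcm}(m_i)$. Then $H_1(M)=0$ if and only if
\begin{enumerate}
\item $H_1(X)=0$;
\item the map $H^2(X)\to\bigoplus_iH^2(D_i;\Z/m_i)$ is onto;
\item the class $mc\in H^2(X^\circ)$ is primitive.
\end{enumerate}
In this case $H_1(X^\circ)=0$ and
$$H_2(M)=\Z^{b_2(X)-1}\oplus\bigoplus_i(\Z/m_i)^{2g(D_i)}.$$
\end{thm}

\begin{lemma}\label{lemma:rank1}
Let $X$ be symplectic or projective, with $b_2(X)=1$ and $H_1(X^\circ)=0$. The orders $n_p$ of its singular points are pairwise coprime. The group $H^2(X)\cong H_2(X^\circ)$ is generated by a class $A$ of positive area with $A^2=N$, where $N=\prod n_p$. The group $H^2(X^\circ)$ is generated by $H=A/N$, and $H$ restricts to a generator on each link.
\end{lemma}

\noindent{\bf{\em Proof.}} Since $H_1(X^\circ)=0$, we have $H^2(X^\circ)=\operatorname{Hom}(H_2(X^\circ),\Z)\cong\Z$. By Lefschetz duality, the sequence of $X^\circ$ relative to the links reads
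$$0\to H_2(X^\circ)\to H^2(X^\circ)\to\bigoplus_p\Z/n_p\to H_1(X^\circ)=0.$$
The first map is the intersection form, which is positive. All assertions follow. \hfill$\square$

\vskip6pt
Let $K_X$ be the canonical class of $X$, in which isotropy surfaces are not taken into account. Put $k=K_X\cdot A$, so that $K_X^2=k^2/N$. A smooth connected curve in $X^\circ$ has class $xA$ with $x\geq1$, and its genus $g$ satisfies
\begin{equation}\label{eq:adj}
2g-2=Nx^2+kx.
\end{equation}

\section{Torsion of Sasakian homology spheres}\label{sec:obstruction}

The aim of this section is the second half of Theorem \ref{thm:main}.

\begin{thm}\label{thm:nosasaki}
No closed Sasakian $5$-manifold $M$ has $H_1(M)=0$ and $H_2(M)$ as in \eqref{eq:H2}.
\end{thm}

Suppose that $M$ is such a manifold, and let $X$ be the base of a quasi-regular Sasakian structure. By Theorem \ref{thm:homology}, Lemma \ref{lemma:rank1} applies to $X$.

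\begin{lemma}\label{lemma:pin}
We have $N=535$ and $K_X^2=169/535$.
\end{lemma}

\noindent{\bf{\em Proof.}} Any two curves in $X$ meet, so the multiplicities of the isotropy curves are pairwise coprime. Hence, for a prime $p\mid m_j$, the $p$-torsion of $H_2(M)$ comes from a single isotropy curve, and this curve has genus $g_j$.

The orbifold Bogomolov--Miyaoka--Yau inequality gives $\sum_p(1-1/n_p)\leq3$ (\cite{KNS}, \cite{KM}; see also \cite{K3}). As the $n_p$ are pairwise coprime, $X$ has at most four singular points. So at most eight isotropy curves leave $X^\circ$. Divide $9,\dots,35$ into nine consecutive triples. For one triple $j-1,j,j+1$ the three curves lie in $X^\circ$. By \eqref{eq:adj}, there are positive integers $x_u$ with
$$Nx_u^2+kx_u=535u^2+13u,\qquad u=j-1,\,j,\,j+1.$$
Solving for the positive root, we get
$$x_u=\sqrt{\tfrac{535}{N}}\;\varphi\big(u+\tfrac{13}{1070}\big)-\tfrac{k}{2N},$$
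where
$$\varphi(v)=\sqrt{v^2+\delta},\qquad \delta=\tfrac1{2140}\big(\tfrac{k^2}{N}-\tfrac{169}{535}\big).$$
Therefore the integer $x_{j+1}-2x_j+x_{j-1}$ equals $\sqrt{535/N}\,\varphi''(v)$ for some $v>9$. Here $\varphi''(v)=\delta(v^2+\delta)^{-3/2}$.

If $\delta\geq0$, then $0\leq\varphi''(v)\leq 2/(3\sqrt3\,v)$, the maximum over $\delta$ being attained at $\delta=2v^2$. So $535\,\varphi''(v)^2\leq2140/2187<1$. If $\delta<0$, then $|\delta|<10^{-3}$ and again $535\,\varphi''(v)^2<1$. Thus the integer above is zero, and $\delta=0$. Now $\sqrt{535/N}=x_{j+1}-x_j$ is an integer. Since $535=5\cdot107$ is squarefree, $N=535$. \hfill$\square$

\vskip6pt
We recall some formulas for the minimal resolution $\rho:Y\to X$. A point of type $\frac1n(1,q)$ is resolved by a chain $C_1,\dots,C_s$ with $C_i^2=-c_i$, where $n/q=[c_1,\dots,c_s]$ is the Hirzebruch--Jung continued fraction. Let $l_i$ and $r_i$ be the numerators of $[c_1,\dots,c_{i-1}]$ and $[c_{i+1},\dots,c_s]$, with $l_1=r_s=1$. Then $r_1=q$, and $q'=l_s$ is the inverse of $q$ modulo $n$. For $i\leq j$, the $(i,j)$ entry of the inverse of the matrix $(-C_i\cdot C_j)$ is $l_ir_j/n$. We have $\rho^*K_X=K_Y+\Delta$, where the point contributes
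$$\Delta_p=\sum_i\Big(1-\frac{l_i+r_i}{n}\Big)C_i,\qquad -\Delta_p^2\equiv\frac{q+q'+2}{n}\pmod\Z.$$

\begin{lemma}\label{lemma:sing}
The surface $X$ has exactly two singular points, of types $\frac15(1,2)$ and $\frac1{107}(1,70)$.
\end{lemma}

\noindent{\bf{\em Proof.}} Since $K_X^2=K_Y^2-\Delta^2$, we have
$$\sum_p\frac{q_p+q_p'+2}{n_p}\equiv\frac{169}{535}\pmod\Z.$$
For a single point of order $535$ this gives $q+q'\equiv60$, hence $(q-30)^2\equiv43$, modulo $107$. This is impossible, because $\big(\frac{43}{107}\big)=-\big(\frac{107}{43}\big)=-\big(\frac{64}{43}\big)=-1$. So there are two points, of orders $5$ and $107$. For them the congruence gives $q+q'\equiv0\pmod5$ and $q+q'\equiv96\pmod{107}$. Together with $qq'\equiv1$, this forces $\{q,q'\}=\{2,3\}$ and $\{q,q'\}=\{26,70\}$. \hfill$\square$

\vskip6pt
Theorem \ref{thm:nosasaki} now follows from the next result.

\begin{prop}\label{prop:noalg}
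There is no normal projective surface $X$ with the Betti numbers of $\C P^2$ whose singular set consists of two points of types $\frac15(1,2)$ and $\frac1{107}(1,70)$.
\end{prop}

\noindent{\bf{\em Proof.}} Suppose that $X$ exists. Its minimal resolution $Y$ contains two chains
\begin{equation}\label{eq:chains}
(C_1,\dots,C_{10})=[2,3,2,2,2,2,2,2,2,5],\qquad (B_1,B_2)=[3,2].
\end{equation}
We have $b_1(Y)=0$, $b_2(Y)=13$ and $p_g(Y)=0$, so $K_Y^2=-3$. Let $a_i$ be the coefficient of $C_i$ in $\Delta$. The data of the long chain are
$$
\begin{array}{c|cccccccccc}
i&1&2&3&4&5&6&7&8&9&10\\ \hline
l_i&1&2&5&8&11&14&17&20&23&26\\
r_i&70&33&29&25&21&17&13&9&5&1\\
535a_i&180&360&365&370&375&380&385&390&395&400
\end{array}
$$
The coefficients of $B_1$ and $B_2$ are $214/535$ and $107/535$. It follows that $\Delta^2=-1774/535$ and $K_X^2=169/535$.

The chains span a sublattice of squarefree discriminant $535$ in the unimodular lattice $H^2(Y)/\text{torsion}$. It is therefore primitive, and its orthogonal complement has a generator $A$ with $A^2=535$. We choose the sign of $A$ so that $\rho^*K_X=\frac{13}{535}A$.

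\vskip6pt
\noindent{\it Step 1. There is a $(-1)$-curve $E$ which meets $C_2$ and $B_1$ once each, and meets no other curve of the chains.}

Put $t=0.69$. Then
$$(K_Y+t\Delta)^2=\frac{169-1774(1-t)^2}{535}<0,$$
so $K_Y+t\Delta$ is not nef. By the cone theorem \cite{KoM}, it is negative on an extremal ray spanned by a curve $E$. On a curve $C$ of the chains it has degree $(1-t)K_Y\cdot C\geq0$. Hence $E$ is not in the chains, $\Delta\cdot E\geq0$ and $K_Y\cdot E<0$. As $Y$ has Picard number greater than two, $E$ is a $(-1)$-curve. Moreover $\Delta\cdot E<1/t$.

Put $e=A\cdot E$, a nonzero integer. Put also
$$n_i=E\cdot C_i,\quad \beta_i=E\cdot B_i,\quad \lambda=535\sum_ia_in_i,\quad w=2\beta_1+\beta_2.$$
Computing $K_X\cdot\rho(E)$ and $\rho(E)^2$ in two ways, we obtain
\begin{gather}
\lambda+107w=535+13e,\label{eq:lin}\\
5Q+107(2\beta_1^2+2\beta_1\beta_2+3\beta_2^2)=535+e^2,\label{eq:quad}
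\end{gather}
where $Q=\sum_{i,j}n_in_j\,l_{\min(i,j)}r_{\max(i,j)}$. The bound $\Delta\cdot E<1/t$ gives $e\leq18$. Modulo $13$, equation \eqref{eq:lin} says that
\begin{equation}\label{eq:cong}
w\equiv9(2-\lambda)\pmod{13}.
\end{equation}

Suppose that $e<0$, so that $\lambda+107w<535$. If $\lambda=0$ or $180$, then $w\leq4$, whereas \eqref{eq:cong} gives $w\equiv5$ or $10$. Otherwise $\lambda$ is one of $360,365,\dots,400$ and $w\leq1$. Then \eqref{eq:cong} requires $\lambda\equiv2$ or $12\pmod{13}$, which holds for none of these nine numbers.

Thus $1\leq e\leq18$, and \eqref{eq:quad} gives
$$Q\leq171,\qquad 2\beta_1^2+2\beta_1\beta_2+3\beta_2^2\leq8.$$
The second inequality leaves $(\beta_1,\beta_2)=(0,0),(0,1),(1,0),(1,1),(2,0)$, with $w=0,1,2,3,4$ respectively.

To use the first one, describe $(n_i)$ by the multiset containing $i$ with multiplicity $n_i$. The value of $Q$ increases with the multiset, and on $\{1\},\dots,\{10\}$ it is
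$$70,\ 66,\ 145,\ 200,\ 231,\ 238,\ 221,\ 180,\ 115,\ 26.$$
The only pairs with $Q\leq171$ are $\{1,10\}$, $\{2,10\}$ and $\{10,10\}$. The triples $\{1,10,10\}$, $\{2,10,10\}$, $\{10,10,10\}$ have $Q=178,178,234$. The following table lists the remaining cases, with the residue of $w$ required by \eqref{eq:cong}.
$$
\begin{array}{c|ccccccccc}
&\emptyset&\{1\}&\{2\}&\{3\}&\{9\}&\{10\}&\{1,10\}&\{2,10\}&\{10,10\}\\ \hline
\lambda&0&180&360&365&395&400&580&760&800\\
w&5&10&2&9&12&6&11&3&7
\end{array}
$$
Since $w\leq4$, only $\{2\}$ and $\{2,10\}$ survive. The latter gives $e=42$ in \eqref{eq:lin}. So the multiset is $\{2\}$ and $(\beta_1,\beta_2)=(1,0)$, as claimed.

\vskip6pt
\noindent{\it Step 2. A double cover.}

Contract $E$. We get a smooth surface $Z$ with $\chi(\mathcal O_Z)=1$, $p_g=0$ and $K^2=-2$, where $K=K_Z$. We keep the names of the curves. Now $C_1,\dots,C_8,B_1,B_2$ are $(-2)$-curves. They form a tree $\mathcal R$ of type $E_{10}$, with centre $C_2$ and arms $(C_1)$, $(B_1,B_2)$ and $(C_3,\dots,C_8)$. The divisor
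\begin{align*}
L={}&115C_1+231C_2+195C_3+160C_4+126C_5\\
&+93C_6+61C_7+30C_8+153B_1+76B_2
\end{align*}
has degree $1$ on each component of $\mathcal R$. So $L$ is nef and $L^2>0$. Also $L\cdot C_9>0$ and $L\cdot C_{10}=L\cdot K=0$. Note that an effective divisor orthogonal to $L$ is disjoint from $\mathcal R$ and does not contain $C_9$.

Consider $G=2K+C_{10}$. From $C_{10}^2=-5$ and $K\cdot C_{10}=3$ we get $G^2=K\cdot G=-1$. By the Riemann--Roch theorem, $G$ or $K-G=-K-C_{10}$ is effective. Both classes are orthogonal to $L$. The second has degree $-1$ on $C_9$, so it is not effective. Hence there is a divisor $W\in|G|$, and it is disjoint from $\mathcal R$.

The divisor $W+C_{10}$ is the zero divisor of a section of $2(K+C_{10})$. This section is not the square of a section of $K+C_{10}$. Indeed, a square root would vanish on $C_{10}$, and $K$ would be effective. So the associated double cover of $Z$ is irreducible. Let $\widetilde Z$ be a projective resolution of it, obtained by modifying it only over $W+C_{10}$.

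The cover is unramified over $\mathcal R$, and $\mathcal R$ is simply connected. Hence its preimage consists of two disjoint copies of $\mathcal R$. They carry divisors $L_1,L_2$ with $L_1^2=L_2^2=L^2>0$ and $L_1\cdot L_2=0$. This contradicts the Hodge index theorem on $\widetilde Z$. \hfill$\square$

\section{A symplectic sphere in an elliptic surface}\label{sec:braid}

We now realize the chains \eqref{eq:chains} symplectically. Let $\sigma_1,\sigma_2,\sigma_3$ be the standard generators of the braid group on four strands, and let $\Omega=(\sigma_2\sigma_1\sigma_3)^2$ be the half twist. Recall that $\sigma_1\Omega=\Omega\sigma_3$ and $\sigma_3\Omega=\Omega\sigma_1$. Put
$$\tau_{a,c}=(\sigma_1^a\sigma_3^c)\,\sigma_2\,(\sigma_1^a\sigma_3^c)^{-1}.$$

\begin{lemma}\label{lemma:braid}
The product $\tau_{0,0}\,\tau_{2,1}\,\tau_{5,2}\,\tau_{7,3}$ is conjugate to $\Omega^3\sigma_1^{-7}\sigma_3^{-7}$.
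\end{lemma}

\noindent{\bf{\em Proof.}} The braid relations give
\begin{align*}
(\sigma_2\sigma_1\sigma_3)^3&=\sigma_2\sigma_1(\sigma_3\sigma_2\sigma_3)\sigma_1\sigma_2\sigma_1\sigma_3\\
&=(\sigma_2\sigma_1\sigma_2)\sigma_3(\sigma_2\sigma_1\sigma_2)\sigma_1\sigma_3
=\sigma_1\,\sigma_2\sigma_1^2\sigma_3\,\sigma_2\sigma_1^2\sigma_3.
\end{align*}
Squaring, we find
\begin{align*}
\sigma_1^{-1}\Omega^3&=\sigma_2(\sigma_1^2\sigma_3)\,\sigma_2(\sigma_1^3\sigma_3)\,\sigma_2(\sigma_1^2\sigma_3)\,\sigma_2(\sigma_1^2\sigma_3)\\
&=\tau_{0,0}\,\tau_{2,1}\,\tau_{5,2}\,\tau_{7,3}\,\sigma_1^9\sigma_3^4.
\end{align*}
So the product equals $\Omega^3\sigma_1^{-9}\sigma_3^{-5}$. It remains to conjugate by $\sigma_3^2$. \hfill$\square$

\vskip6pt
In $\C^2$, with coordinates $(x,y)$, consider the two holomorphic punctured discs
$$\Gamma_\pm:\quad x=t^2,\quad y=t^3\pm t^{-4},\qquad |t|\geq\sqrt2.$$
Over the circle $|x|=2$ they form a closed braid with the four strands $y=x^{3/2}(\pm1\pm x^{-7/2})$. The factor $x^{3/2}$ contributes $\Omega^3$. Within each of the two close pairs of strands, $x^{-7/2}$ contributes seven negative half twists. So this braid is $\Omega^3\sigma_1^{-7}\sigma_3^{-7}$.

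Regard $\Gamma_+\cup\Gamma_-$ as a map from $\{|x|\geq2\}$ to the space of unordered quadruples of distinct points of $\C$. By Lemma \ref{lemma:braid}, it extends smoothly to the complement of four points $x_i$, with the four braids $\tau_{a,c}$ as monodromies. Near $x_i$ we may take it of the form $\{y_0\pm\sqrt{x-x_i},\,y',\,y''\}$ with constants $y_0,y',y''$. Its graph closes up to a smooth properly embedded surface $T_0\subset\C^2$.

The projection $x:T_0\to\C$ is a fourfold covering with four simple branch points, and we use it to orient $T_0$. The surface is holomorphic near the branch points and for $|x|\geq2$. The four monodromies permute the sheets by $(23),(24),(13),(14)$, so $T_0$ is connected. It has Euler characteristic zero and two ends. Thus it is an annulus.

\begin{lemma}\label{lemma:pi1}
The group $\pi_1(\C^2\setminus T_0)$ is cyclic, generated by a meridian of $T_0$.
\end{lemma}

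\noindent{\bf{\em Proof.}} Let braids act on the free group on the meridians $\alpha_1,\dots,\alpha_4$ of a vertical line by
$$\sigma_i(\alpha_i)=\alpha_i\alpha_{i+1}\alpha_i^{-1},\qquad\sigma_i(\alpha_{i+1})=\alpha_i.$$
(The opposite convention leads to the opposite group.) Put $y_j=\sigma_1^j(\alpha_2)$ and $z_j=\sigma_3^j(\alpha_3)$. The products $y_{j+1}y_j$ and $z_{j+1}z_j$ do not depend on $j$. By the Zariski--van Kampen theorem, our group is generated by $y_0,y_1,z_0,z_1$, and $\tau_{a,c}$ imposes the relation $y_a=z_c$. So $(z_0,z_1,z_2,z_3)=(y_0,y_2,y_5,y_7)$. The group is therefore generated by $u=y_0$ and $p=y_1y_0$, and
\begin{equation}\label{eq:rel}
y_2y_0=y_5y_2=y_7y_5.
\end{equation}
We have $y_1=pu^{-1}$ and $y_{j+2}=py_jp^{-1}$. Put $s_i=u^i(pu^{-2})u^{-i}$. Then
\begin{align*}
y_2y_0&=pup^{-1}u=s_0s_1^{-1}u^2,\\
y_5y_2&=p^3u^{-1}p^{-1}up^{-1}=s_0s_2s_4s_3^{-1}s_2^{-1}u^2,\\
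y_7y_5&=p^4u^{-2}p^{-2}=s_0s_2s_4s_6s_4^{-1}s_2^{-1}u^2.
\end{align*}
Any relation among the $s_i$ remains valid when all indices are shifted. The second equality of \eqref{eq:rel} gives $s_{i+3}=s_i^{-1}s_{i+1}$. The first gives $s_1^{-1}s_2s_3=s_2s_4$, that is, $s_4s_3=s_2s_4$, and so $s_is_{i+2}=s_{i+2}s_{i+1}$. Hence
$$s_4=s_1^{-1}s_2=(s_{-1}s_1)^{-1}s_0=s_0^{-1}s_1^{-1}s_0,\qquad s_2s_4=s_4s_3=s_0^{-1}.$$
Thus $s_0s_2s_4=1$, and also $s_2s_4s_6=1$. Now $y_2y_0=y_7y_5$ reads $s_1^{-1}=(s_2s_4)^{-1}=s_0$. So $s_{i+1}=s_i^{-1}$ for all $i$, and $s_1=s_0s_3=1$. Therefore $p=u^2$. \hfill$\square$

\begin{prop}\label{prop:Y}
There is a closed simply connected symplectic $4$-manifold $(Y,\omega)$ with $b_2(Y)=13$, containing a union $\Theta$ of fourteen symplectic spheres which meet orthogonally and positively, such that:
\begin{enumerate}
\item $\Theta$ consists of the two chains \eqref{eq:chains} and two $(-1)$-spheres $E_1,E_2$. The sphere $E_1$ meets $C_2$ and $B_1$, the sphere $E_2$ meets $C_9$ and $C_{10}$, each once, and there are no other intersections;
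\item $\pi_1(Y\setminus\Theta)$ is cyclic;
\item the complement $X^\circ$ of the two chains is simply connected.
\end{enumerate}
\end{prop}

\noindent{\bf{\em Proof.}} Let $S$ be the rational elliptic surface obtained by resolving the pencil of cubics $y^2-x^3=h$. The complement of $\C^2$ in $S$ consists of the fibre over $h=\infty$, of type $II^*$,
$$F=3C_1+6C_2+5C_3+4C_4+3C_5+2C_6+C_7+4B_1+2B_2,$$
and a section $C_8$ meeting $C_7$. These ten curves span $H_2(S)$. The function $x$ extends to a morphism $S\to\C P^1$.

Let $o$ be the point of $C_8$ with $h=0$. The functions $h$ and $\zeta=x/y$ are local coordinates at $o$, and $C_8=\{\zeta=0\}$. On $\Gamma_\pm$ we have
$$h=\pm2t^{-1}+t^{-8},\qquad\zeta=t^{-1}(1\pm t^{-7})^{-1}.$$
So $\Gamma_\pm$ close up to holomorphic discs through $o$, transverse to each other and to $C_8$. The closure $T$ of $T_0$ is thus an immersed sphere with one node, at $o$. It misses $F$ and $T\cdot C_8=2$. Hence $[T]=2[F]$ and $T^2=0$.

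Blow up $o$. Call the exceptional curve $C_9$, and the strict transform of $T$ call $C_{10}$. Next blow up the point $C_2\cap B_1$ and one of the two points of $C_9\cap C_{10}$, with exceptional curves $E_1$ and $E_2$. This gives a projective surface $Y$ and a configuration $\Theta$ as in (1).

Take $\omega=\omega_0+\kappa\,x^*\omega_1$, where $\omega_0$ and $\omega_1$ are K\"ahler forms on $Y$ and $\C P^1$, and $\kappa>0$. This is a K\"ahler form. The sphere $C_{10}$ is holomorphic outside a compact set on which $x$ is an orientation preserving local diffeomorphism. So $C_{10}$ is symplectic for large $\kappa$. The other spheres are holomorphic, and all intersections are transverse and positive. A small isotopy makes them orthogonal (\cite{MRT}, Lemma 6).

Since $Y\setminus\Theta=\C^2\setminus T_0$, Lemma \ref{lemma:pi1} gives (2). The group is generated by the meridian $\mu$ of $C_{10}$. In $H_2(Y)$ the equality $[T]=2[F]$ becomes
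$$C_{10}+2C_9+3E_2-20E_1-2F=0,$$
where $F$ now stands for the same combination of the strict transforms. Linking with this null-homologous cycle is a homomorphism $\pi_1(Y\setminus\Theta)\to\Z$. It sends each meridian to the corresponding coefficient, so it sends $\mu$ to $1$ and is an isomorphism. The meridians of $E_2$ and $E_1$ are therefore $\mu^3$ and $\mu^{-20}$. Both are trivial in $X^\circ$, which proves (3). \hfill$\square$

\begin{rem}{\rm
The sphere $T$ cannot be holomorphic, since $h$ is bounded and nonconstant on it. The factorization in Lemma \ref{lemma:braid} was found by lifting the monodromy of the elliptic $K3$ surface with singular fibres $I_{14}^*+4I_1$. The tree $E_{10}$, which is responsible for the obstruction, is also known from exceptional Enriques surfaces in characteristic two \cite{ES}.}
\end{rem}

A chain of symplectic spheres as in \eqref{eq:chains} can be contracted to a cyclic quotient point, without changing $\omega$ outside a prescribed neighbourhood. Indeed, the chain has arbitrarily small toric neighbourhoods, and one restores the truncated corner of the moment polygon (\cite{Sy}; \cite{M2}, Proposition 11). Contracting both chains we get a symplectic orbifold $X$ with $b_2(X)=1$ and smooth locus $X^\circ$. Together with Proposition \ref{prop:noalg}, this proves Theorem \ref{thm:plane}.

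From now on $X$ is this orbifold. Consider the class
\begin{align*}
A={}&3C_1+6C_2+10C_3+14C_4+18C_5+22C_6+26C_7+30C_8\\
&+34C_9+12C_{10}+2B_1+B_2+5E_1+26E_2.
\end{align*}
It is orthogonal to both chains, and $A\cdot E_1=3$, $A\cdot E_2=20$. Using the adjunction formula for the spheres, we get
\begin{equation}\label{eq:A}
A^2=535,\qquad K_Y\cdot A=6+36+2-5-26=13.
\end{equation}
So $A$ is the generator of $H_2(X^\circ)$ from Lemma \ref{lemma:rank1}.

\section{A construction of $K$-contact non Sasakian homology spheres}\label{sec:construct}

We need symplectic surfaces in the classes $jA$, together with control of the fundamental group of their complement. The smoothing of $\Theta$ used below is a known technique (compare \cite{LU} and \cite{MR}, Section 2). The argument for the fundamental group is modelled on Nori's \cite{N}.

\begin{prop}\label{prop:surfaces}
For any finite set $I$ of positive integers there are connected symplectic surfaces $D_j\subset X^\circ\subset Y$, $j\in I$, such that $[D_j]=jA$, the union $\Theta\cup\bigcup_jD_j$ has only transverse positive double points, and the fundamental group of its complement in $Y$ is nilpotent.
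\end{prop}

\noindent{\bf{\em Proof.}} We add the surfaces one at a time, starting from Proposition \ref{prop:Y}(2). Let $D'$ be the union of those already constructed, and put $U=Y\setminus(\Theta\cup D')$. We assume that $\pi_1(U)$ is nilpotent and construct a surface $D$ in the class $jA$.

\vskip6pt
\noindent{\it Step 1. The surface.}

Write $jA=\sum a_\nu\Theta_\nu$, where $\Theta_\nu$ are the fourteen spheres. All $a_\nu$ are positive. Choose $3j$ points on $E_1$ and $20j$ points on $E_2$, lying neither on the other spheres nor on $D'$. Call them base points. At each of them take a Darboux chart $(z,w)$ in which $\Theta=\{z=0\}$. Choose a compatible almost complex structure which is standard in these charts and makes all $\Theta_\nu$ holomorphic.

Let $s_\nu$ be a section of the line bundle dual to $\Theta_\nu$, which vanishes exactly on $\Theta_\nu$ and has nonzero complex linear derivative there. Then $\bar\partial s_\nu=O(|s_\nu|)$. The product $s=\prod s_\nu^{a_\nu}$ is a section of the line bundle $\mathcal L$ dual to $jA$.

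The degree of $\mathcal L$ on each sphere equals the number of base points on it. So $\mathcal L$ has a smooth section $\theta$ which equals $w$, in a suitable trivialization, near each base point, and has no other zeros near $\Theta$. Put
$$f=\theta/s:Y\setminus\Theta\to\C.$$
Any neighbourhood of $\Theta$ contains the set $\{|f|\geq R\}$ for large $R$. On this set
$$\frac{df}{f}=\frac{\nabla\theta}{\theta}-\sum_\nu a_\nu\frac{\nabla s_\nu}{s_\nu}.$$
The $(0,1)$-part of this form is bounded near $\Theta$. The norm of its $(1,0)$-part tends to infinity as we approach $\Theta$, because at any point of $\Theta$ the forms which are divided by vanishing sections are linearly independent. Hence, for large $R$, the value $R$ is regular and the tangent planes of $f^{-1}(R)$ are nearly complex, thus symplectic.

Let $D=\{\theta=Rs\}$. It is the union of $f^{-1}(R)$ and the base points. At a base point $D$ is smooth and tangent to $\{w=0\}$, since $E_1$ and $E_2$ have coefficients greater than one. So $D$ is a symplectic surface of class $jA$. It misses the chains, and it meets $E_1$ and $E_2$ transversely and positively. Each component of $D$ represents a positive multiple of $A$. Two components would have to intersect, so $D$ is connected.

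Every point of $\Theta$ has a smooth chart $(z_1,z_2)$ in which $\Theta\cup D'$ is a union of coordinate axes and
\begin{equation}\label{eq:mono}
f=z_1^{-a}z_2^{\,b},\qquad a>0,\quad b\in\Z.
\end{equation}
To get it, absorb a nowhere vanishing factor of $f$ into $z_1$. At a point of $\Theta\cap D'$ we have $b=0$ and $D'=\{z_2=0\}$. There $D$ consists of $a$ discs parallel and $C^1$-close to $E_1$ or $E_2$. It follows that, for large $R$, the surface $D$ meets $D'$ transversely and positively, and there are no triple points.

\vskip6pt
\noindent{\it Step 2. A fibration.}

In a chart \eqref{eq:mono}, dilations and rotations of $z_1$ preserve $\Theta\cup D'$ and cover dilations and rotations of the values of $f$. By a partition of unity we get two smooth vector fields on $Y$, tangent to all components of $\Theta\cup D'$, which near $\Theta$ lift the radial and the angular field of $\C^*$. Their flows are complete and preserve $U$. So for some $R_0$ the map
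$$f:U\cap\{|f|\geq R_0\}\to\{\lambda\in\C:|\lambda|\geq R_0\}$$
is a locally trivial fibration, and $U$ deformation retracts onto $U_0=U\cap\{|f|\leq R_0\}$. We take $R>R_0$. The fibre over $R$ is the connected surface $\Phi=D\cap U$.

\vskip6pt
\noindent{\it Step 3. The fundamental group.}

The surface $D$ meets $E_1$, $E_2$ and every component of $D'$. Small loops around the punctures of $\Phi$ are meridians of these surfaces. The quotient of $H_1(U)$ by these meridians is $H_1(X^\circ)=0$. So $H_1(\Phi)\to H_1(U)$ is onto. A subgroup of a nilpotent group which surjects onto the abelianization is the whole group. Hence $\pi_1(\Phi)\to\pi_1(U)$ is onto. By radial transport, the fibre $\Phi_0$ over $R_0$ has the same property with respect to $\pi_1(U_0)\cong\pi_1(U)$.

The space $U\setminus D$ is the union of $U_0$ and a fibration over $\{|\lambda|\geq R_0,\ \lambda\neq R\}$. By van Kampen's theorem, its fundamental group is generated by the image of $\pi_1(U_0)$ and one meridian $\mu_D$ of $D$. We take $\mu_D$ over a loop which runs from $R_0$ along the real axis, encircles $R$ and returns. The fibration is trivial over a disc containing this loop, so $\mu_D$ can be chosen to commute with $\pi_1(\Phi_0)$. Then it commutes with the image of $\pi_1(U_0)$, and so it is central. The quotient of $\pi_1(U\setminus D)$ by $\mu_D$ is $\pi_1(U)$. Thus $\pi_1(U\setminus D)$ is nilpotent. \hfill$\square$

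\subsection{Proof of Theorem \ref{thm:main}}
Take the surfaces $D_j$, $j\in I$, of Proposition \ref{prop:surfaces}. By \eqref{eq:A} and the adjunction formula, $D_j$ has genus $g_j$. Make their mutual intersections orthogonal by a small isotopy, and contract the chains inside a neighbourhood disjoint from them. Give $D_j\subset X$ the multiplicity $m_j$, and put $m=\prod m_j$.

In $H^2(X^\circ)=\Z H$ we have $[D_j]=535j\,H$. The number $535j\,m/m_j$ is prime to $m_j$. Let $b_j$ be its inverse modulo $m_j$. Then there is an integer $b$ with
$$bm+\sum_{j\in I}535j\,b_j\frac m{m_j}=1.$$
This equation shows that $b$ is prime to $535$. So $B=bH$ restricts to a generator on both links. By Section \ref{sec:seifert}, the data $B$ and $b_j$ define a smooth Seifert bundle $M'\to X$, whose Chern class \eqref{eq:c1} is $c=H/m$. Since $b_2(X)=1$, this is the class of a multiple of the orbifold symplectic form. Hence $M'$ is $K$-contact.

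We check the conditions of Theorem \ref{thm:homology}. The first holds because $X^\circ$ is simply connected. The second holds because $A\cdot D_j=535j$ is prime to $m_j$ and the $m_j$ are pairwise coprime. The third holds because $mc=H$. So $H_1(M')=0$, and $H_2(M')$ is the group \eqref{eq:H2}.

The part of $M'$ over $Y\setminus(\Theta\cup\bigcup D_j)$ is a principal circle bundle. Its fundamental group is a central extension of a nilpotent group, hence nilpotent. Its complement in $M'$ has codimension at least two. So $\pi_1(M')$ is nilpotent, and being perfect it is trivial.

Finally, $w_2(M')$ is the reduction of the first Chern class of the contact distribution, which lies in $H^2(M')=0$. Thus $M'$ is spin, and by Smale's theorem \cite{Sm} it is diffeomorphic to $M$. The last assertion is Theorem \ref{thm:nosasaki}. \hfill$\square$

\begin{rem}{\rm
Mu\~noz and Tralle \cite{MT2} proved that a simply connected spin $5$-manifold with $H_2=\Z^r\oplus\bigoplus(\Z/m_j)^{2g_j}$ is Sasakian whenever $r\geq1$ and the $m_j$ are pairwise coprime. So each of our manifolds $M$ becomes Sasakian after one connected sum with $S^2\times S^3$.}
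\end{rem}

\section{A $K$-contact flow on the five-sphere}\label{sec:by}

If no isotropy surfaces are used, the total space is the sphere itself. It is Sasakian, of course, but the orbifold $X$ is still visible in the Reeb flow.

\begin{cor}
The sphere $S^5$ has a $K$-contact form whose Reeb flow is a circle action with exactly two exceptional orbits, of orders $5$ and $107$, and is not smoothly conjugate to the Reeb flow of any Sasakian structure.
\end{cor}

\noindent{\bf{\em Proof.}} Let $M_0\to X$ be the Seifert bundle with Chern class $H$ and no isotropy surfaces. It is $K$-contact by Section \ref{sec:seifert}. Over the simply connected manifold $X^\circ$ it is a circle bundle with primitive Euler class, so $\pi_1(M_0)=1$. By Theorem \ref{thm:homology}, $H_2(M_0)=0$. Hence $M_0$ is diffeomorphic to $S^5$ \cite{Sm}.

A Sasakian structure with this Reeb flow would be quasi-regular. Its orbit space would be a normal projective surface diffeomorphic to $X$ as an orbifold. Both intersection forms are positive, so the diffeomorphism would preserve orientations, and therefore the types of the singular points. This contradicts Proposition \ref{prop:noalg}. \hfill$\square$

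\end{document}
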